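# Covariant boundary data for the Einstein equations with an arbitrary timelike boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the initial boundary value problem for the vacuum Einstein equations is locally well posed when one prescribes the conformal class of the boundary metric $\gamma$ and the scalar $R_\gamma+2\mu H$. Here $R_\gamma$ is the scalar curvature of $\gamma$, $H$ is the mean curvature, and $\mu$ is a sufficiently large constant. These data are local, diffeomorphism covariant, and free apart from corner conditions. Every smooth vacuum spacetime with compact slices and timelike boundary is covered, so no umbilicity or convexity is required. This answers Friedrich's geometric uniqueness question, locally in time, in all dimensions and for every cosmological constant.

## 1. Introduction

### 1.1 Notation

Let $\Sigma$ be a compact $n$-manifold, $n\ge2$, with boundary $S$. Put
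$$M=[0,t_*]\times\Sigma,\qquad \mathcal T=[0,t_*]\times S.$$
The slices are $\Sigma_t$ and $S_t$, and $M_t$, $\mathcal T_t$ are the parts lying over $[0,t]$. Everything is smooth.

A *metric* is a Lorentzian metric $g$ on $M$ for which the $\Sigma_t$ are spacelike and $\mathcal T$ is timelike, with $t$ increasing to the future. Fix $\Lambda\in\mathbb R$. The metric is *vacuum* if
$$\mathcal G(g):=\operatorname{Ric}(g)-\Lambda g=0 .$$

We use three unit vectors: the outward normal $N$ of $\mathcal T$, the future normal $\nu$ of $\Sigma_t$, and the future normal $T$ of $S_t$ within $\mathcal T$. The fundamental forms of $\Sigma_0$ are $g_\Sigma$ and $K$. Those of $\mathcal T$ are $\gamma$ and $\chi=g(\nabla_\cdot N,\cdot)$, and $H=\operatorname{tr}_\gamma\chi$. The corner angle $\omega$ is defined on $S_0$ by $\sinh\omega=g(\nu,N)$.

### 1.2 Previous results

Friedrich–Nagy [12] and Kreiss–Reula–Sarbach–Winicour [14] proved well-posedness with boundary data that depend on a gauge. Friedrich [11] observed that such data do not tell us whether two solutions are isometric. He asked whether this *geometric uniqueness* problem can be overcome without conditions on the geometry of the boundary. The best previous results that I know are the following.

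- Fournodavlos and Smulevici proved existence and geometric uniqueness for totally geodesic boundaries, $\chi=0$ [9], and then for umbilic ones, $\chi=\lambda\gamma$ [10]. These conditions contain no free functions.
- An and Anderson [3] proved well-posedness for Dirichlet data $\gamma$ under a convexity assumption. It requires the Brown–York tensor $H\gamma-\chi$ to be Lorentzian up to sign. Both the Dirichlet and the Neumann problem are ill posed where $\chi=0$ [2].
- For general boundaries, An and Anderson obtained well-posedness with data that involve an auxiliary wave map [1], or a bulk volume density that is not invariant under diffeomorphisms fixing the boundary [4]. Stevens and Valiente Kroon [18] treat boundaries ruled by conformal geodesics.
- The main candidate for unrestricted covariant data was Anderson's pair $([\gamma],H)$ [6, 2]. Liu, Reall, Santos and Wiseman [16] showed that its linearization is ill posed at the round cylinder in Minkowski space.

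The existence of geometric boundary data that are well posed in general is described as a longstanding open question in [5]; see also [7].

### 1.3 The result

Fix $\mu\in\mathbb R$ and define on $\mathcal T$
$$\Theta=R_\gamma+2\mu H,\qquad P=(H+\mu)\gamma-\chi .$$
The *data* of $g$ are
$$\mathcal D_\mu(g)=\big(g_\Sigma,\ K,\ \omega;\ [\gamma],\ \Theta\big).$$
We call $g$ *admissible* at a point of $\mathcal T$ if
$$P(T,T)<0\quad\text{and}\quad P\text{ is positive definite on }TS_t. \tag{1.1}$$

A tensor is called *flat* if it vanishes to infinite order at $t=0$. Abstract data $d$ of the above type are *compatible* if they have a *formal solution*. This is a metric $g_0$ with $\mathcal G(g_0)$ flat, which induces the given $(g_\Sigma,K,\omega)$ exactly and the given $([\gamma],\Theta)$ to infinite order at $t=0$.

Compatibility is clearly necessary for solvability. It expresses the constraint equations and the corner conditions, and it restricts only the Taylor series of the boundary data at $t=0$. Compatible data are *admissible* if a formal solution satisfies (1.1) on $S_0$. By Section 5, this does not depend on the formal solution.

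**Theorem 1.**

(a) *Existence.* All compatible, admissible data are induced by a vacuum metric on $M_\epsilon$ for some $\epsilon>0$.

(b) *Geometric uniqueness.* If two vacuum metrics have the same admissible data, they are isometric near $\Sigma_0$, by a map that is the identity on $\Sigma_0\cup\mathcal T$.

(c) *Stability.* Let $g$ be vacuum on $M$ and admissible on all of $\mathcal T$. Let $d_i$ be compatible data with $d_i\to\mathcal D_\mu(g)$ in $C^\infty$. Then, for large $i$, there are vacuum metrics $g_i$ on all of $M$ with $\mathcal D_\mu(g_i)=d_i$ and $g_i\to g$ in $C^\infty$.

(d) *Every boundary is covered.* Every metric $g$ is admissible on all of $\mathcal T$ for all $\mu$ above a finite threshold $\mu_*(g)$.

**Corollary 2.** Let $(M,g)$ and $(M',g')$ be any two vacuum spacetimes as above, and let $\mu>\max(\mu_*(g),\mu_*(g'))$. The following are equivalent.

1. There is an isometry between neighbourhoods of the initial slices that preserves the initial slice and the timelike boundary.
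2. There are diffeomorphisms between the initial slices, and between neighbourhoods of the corners in $\mathcal T$ and $\mathcal T'$, which agree on the corner and carry $\mathcal D_\mu(g)$ to $\mathcal D_\mu(g')$.

This is the type of criterion Friedrich asked for.

At a totally geodesic boundary every $\mu>0$ is admissible. If $\chi=\lambda\gamma$, every $\mu>-(n-1)\lambda$ is admissible. The solutions of [9, 10] with compact slices therefore lie in a well-posed family with freely variable boundary data. For $n=3$ these data are six functions modulo diffeomorphisms of $\mathcal T$.

The case $\mu=0$ is essentially the Dirichlet problem, and (1.1) is then a case of the assumption in [3]. I do not claim that a single $\mu$ works for all spacetimes. The admissible sets are open, increase with $\mu$, and exhaust the space of solutions.

### 1.4 Method

We use the Nash–Moser theorem. As in An–Anderson [3], we split off a normal displacement $\xi$ of the boundary, which obeys a wave equation coming from the Gauss equation. The auxiliary Dirichlet–Sommerfeld conditions are of the type introduced in [14, 15]. The use of an intrinsic curvature term was suggested by the brane model [8].

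The main new ingredient is the energy estimate of Proposition 7. The components $h(N,\cdot)$ of a metric perturbation satisfy Neumann-type conditions, so their boundary traces lose regularity. We treat these components as a Maxwell potential. The dangerous part of the Maxwell flux then cancels against the energy identity for $\xi$. The term $R_\gamma$ gives the remaining conformal mode a wave equation whose source contains only traces that can be controlled.

## 2. Two standard tools

The connections of $g$ and $\gamma$ are $\nabla$ and $D$. Latin indices and the superscript $\top$ refer to $\mathcal T$. In estimates, norms are taken with a fixed Riemannian metric, and $|w|_1^2=|w|^2+|\nabla w|^2$. Put
$$[w]_t=\int_{\Sigma_t}|w|_1^2+\int_{\mathcal T_t}|w|_1^2 .$$
The second integral includes the normal derivative.

A solution operator is *causal* if the solution for $t\le t_0$ depends only on the data for $t\le t_0$. A linear solution operator is *tame* if, for some $r$ and all $k$,
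$$\|w\|_{H^k}\le C_k\big(\|\text{data}\|_{H^{k+r}}+\|\text{coefficients}\|_{C^{k+r}}\|\text{data}\|_{H^r}\big),$$
uniformly for coefficients in a small $C^r$ neighbourhood.

### 2.1 Triangular boundary conditions

Let $\mathcal A=\Box_g+(\text{terms of order}\le1)$ act on a vector bundle which splits near $\mathcal T$, so that $w=(w_0,\dots,w_p)$. Let $L'=N+T'$, where $T'$ is future timelike and tangent to $\mathcal T$. We call the problem
$$\mathcal Aw=f,\qquad w_0|_{\mathcal T}=b_0,\qquad \big(\nabla_{L'}w_j+B_j(w_0,\dots,w_{j-1})+C_jw\big)\big|_{\mathcal T}=b_j\quad(j\ge1)$$
*triangular* if the $B_j$ have order one and the $C_j$ have order zero. Normal derivatives are allowed in $B_j$.

**Lemma 3.** For flat data, a triangular problem has a unique flat solution, and
$$[w]_t\lesssim\|f\|^2_{L^2(M_t)}+\|b_0\|^2_{H^1(\mathcal T_t)}+\sum_{j\ge1}\|b_j\|^2_{L^2(\mathcal T_t)} .$$
The same holds with $k$ more derivatives on both sides, the additional derivatives on $\mathcal T$ being tangential. The solution operator is tame and causal.

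*Proof.* First let $w$ be scalar, and write $T'=\alpha e$ with $e$ a unit vector and $\alpha>0$. Use a timelike multiplier equal to $e\pm\varepsilon N$ on $\mathcal T$. The energy influx through $\mathcal T$ is
$$(ew)(Nw)\pm\tfrac\varepsilon2\big((Nw)^2+(ew)^2-|\nabla'w|^2\big),$$
where $\nabla'$ is the part of the gradient orthogonal to $e$ and $N$.

With the lower sign, the influx is at most $-\frac\varepsilon4(Nw)^2+C|Dw|^2$. This gives the Dirichlet estimate. With the upper sign, small $\varepsilon$, and $Nw=b-\alpha\,ew$, it is at most $-c|\nabla w|^2+Cb^2$. This gives the estimate for $L'w=b$.

For a system, cut off to a collar and apply these estimates to $w_0,\dots,w_p$ in turn, and also to the interior part. The trace inequality and Gronwall's lemma absorb the lower order terms. Higher order and tame bounds follow by the commutation argument written out in Section 3.4.

Existence for the two scalar problems is classical, since both satisfy the uniform Lopatinskii condition [17]. In a local frame, the system is a triangular array of scalar problems up to lower order terms. A partition of unity therefore gives a right inverse up to an error. In each of the data norms above, the squared norm of the error at time $t$ is bounded by the time integral of the squared norm of the data. The Neumann series thus converges in $C^\infty$. ∎

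### 2.2 The inverse function theorem

Spaces of flat sections over $M$ or $\mathcal T$ are tame Fréchet spaces in the sense of Hamilton [13]. Indeed, extension by zero across $t=0$ and Seeley extension across the other faces make them tame direct summands of spaces of sections over closed manifolds.

Nonlinear differential operators and restriction maps are smooth tame. The Nash–Moser theorem [13, III.1.1.1] states that a smooth tame map between open sets of tame spaces has smooth tame local inverses, provided its derivatives have a smooth tame family of inverses.

**Lemma 4.** Let $\mathcal P$ be a smooth tame map between finite products of spaces of flat sections, defined near $0$, with $\mathcal P(0)=0$. Suppose each $D\mathcal P(w)$ is bijective, with causal inverse satisfying tame estimates. Then $\mathcal P$ has a smooth tame *causal* local inverse near $0$.

For a sequence $\mathcal P_i$ satisfying these hypotheses with uniform bounds, the conclusion is uniform. In particular, if $d_i\to0$, then $\mathcal P_i^{-1}(d_i)$ is defined for large $i$ and tends to $0$.

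*Proof.* The family of inverses is continuous, by the identity $A^{-1}-B^{-1}=A^{-1}(B-A)B^{-1}$. It is then smooth tame [13, II.3.1.1], so the Nash–Moser theorem applies. Take the domain of $\mathcal P^{-1}$ to be convex. With $w_s=\mathcal P^{-1}(d+s(d'-d))$ we have
$$w_1-w_0=\int_0^1D\mathcal P(w_s)^{-1}(d'-d)\,ds,$$
which gives causality. For the last assertion, apply the theorem to $(w_i)\mapsto(\mathcal P_iw_i)$ on the tame space of bounded sequences, graded by $\sup_i\|w_i\|_k$. ∎

Fix a cutoff $\eta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\eta_\epsilon=\eta(t/\epsilon)$. By Taylor's theorem,
$$\eta_\epsilon d\to0\ \text{ in }C^\infty\text{ as }\epsilon\to0,\quad\text{for every flat }d. \tag{2.1}$$

## 3. The linear problem

In this section $g$ is vacuum and admissible on all of $\mathcal T$. Put $L=T+N$.

### 3.1 Geometric formulation

For any metric, the Gauss equation reads
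$$\Theta-Q=\operatorname{tr}_g\mathcal G-2\,\mathcal G(N,N),\qquad Q:=(n-1)\Lambda+H^2-\chi^{ab}\chi_{ab}+2\mu H. \tag{3.1}$$
Note that $\partial Q/\partial\chi_{ab}=2P^{ab}$.

For a symmetric 2-tensor $h$, put $\bar h=h-\frac12(\operatorname{tr}_gh)g$ and $W=\operatorname{div}\bar h$. Then
$$\mathcal G'(h)=-\tfrac12\mathcal Ah+\nabla_{(\alpha}W_{\beta)}, \tag{3.2}$$
where $\mathcal A$ is $\Box_g$ plus a curvature term of order zero. Also $\mathcal G'(\mathcal L_Zg)=0$ for every vector field $Z$.

Dots will denote variations in the direction
$$\dot g=h+\mathcal L_Zg,\qquad Z|_{\mathcal T}=\xi N .$$
The variations $\dot\gamma$ and $\dot\chi$ depend only on $h$ and $\xi$; see (3.4).

Given a flat symmetric tensor $s$ and a flat function $\vartheta$ on $\mathcal T$, we seek flat $(h,\xi,\phi)$ with $\mathcal Ah=0$ in $M$ and
$$\dot\gamma=2\phi\gamma+s,\qquad \bar h(N,L)=0,\qquad W^\top=-W(N)\,T^\flat,\qquad \dot Q=\vartheta,\qquad\dot\Theta=\vartheta\quad\text{on }\mathcal T. \tag{3.3}$$

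**Lemma 5.** Every such solution has $W=0$, and hence $\mathcal G'(h)=0$.

*Proof.* The linearized Bianchi identity applied to (3.2) gives $\Box W+\Lambda W=0$. Write $W_N=W(N)$. Linearizing (3.1) and using the third condition in (3.3), we get
$$0=\dot\Theta-\dot Q=\operatorname{div}W-2(\nabla_NW)(N)=-N(W_N)+D^aW^\top_a+O(W)=-L(W_N)+O(W).$$
So $W$ solves a homogeneous triangular problem, with $w_0=W^\top+W_NT^\flat$ and $w_1=W_N$. Lemma 3 gives $W=0$. ∎

**Proposition 6.** Problem (3.3) has a unique flat solution. The solution operator is causal, and is tame in $(g,s,\vartheta)$.

The proof occupies the rest of this section.

### 3.2 Maxwell variables

Let $x$ be a collar coordinate on $\Sigma$. Near $\mathcal T$, extend $N$ as the unit normal to the level sets of $x$. Extend $T$ as the future unit normal, within those level sets, to the closed *leaves* $\{t,x\text{ constant}\}$. A superscript $S$ denotes the part tangent to the leaves.

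Let $\zeta(x)\in[0,1]$ be a cutoff supported in this collar and equal to $1$ near $\mathcal T$. On $M$ define
$$v=\zeta\,\bar h(N,\cdot),\qquad F=dv,\qquad \rho=\operatorname{div}v,\qquad E=F(T,\cdot).$$
We write $v_Y=v(Y)$. On $\mathcal T$ define
$$\theta=d\xi+v^\top,\qquad\psi=(n-1)\phi+\mu\xi .$$

The unknown is now $U=(h,\xi,\psi)$. The letter $\ell$ denotes various linear expressions of order zero in $U$, whose coefficients are smooth functions of a finite jet of $g$.

The standard variation formulas are
$$\dot\gamma=h^\top+2\xi\chi,\qquad \dot\chi_{ab}=\tfrac12\nabla_Nh_{ab}-D_{(a}v^\top_{b)}-D_aD_b\xi+\ell=\tfrac12\nabla_Nh_{ab}-D_{(a}\theta_{b)}+\ell. \tag{3.4}$$

Put $\tau=\operatorname{tr}_\gamma h^\top$. On $\mathcal T$ we have $v_N=\frac12(h_{NN}-\tau)$, and so $\bar h^\top=h^\top-\tau\gamma-v_N\gamma$. Therefore
$$W_a=F(N,\cdot)_a+D^b(h^\top-\tau\gamma)_{ab}+\ell,\qquad W(N)=\rho+\ell .$$

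With $\tilde s=s-(\operatorname{tr}_\gamma s)\gamma$, the first condition in (3.3) gives
$$h^\top-\tau\gamma=2\xi P-2\psi\gamma+\tilde s,\qquad \dot R_\gamma=-2(n-1)\Box_\gamma\phi-2R_\gamma\phi+R_\gamma'(s).$$
Finally, $\dot Q=2P^{ab}\dot\chi_{ab}+\ell$ and $\dot H=\gamma^{ab}\dot\chi_{ab}+\ell$.

Problem (3.3) is therefore equivalent to the case $\delta=0$ of the following system, in which $X$ ranges over $TS_t$:
$$
\begin{aligned}
&\mathcal Ah=f, &&\text{(S1)}\\
&h^\top+2\xi\chi-\tfrac{2}{n-1}(\psi-\mu\xi)\gamma=b_2, &&\text{(S2)}\\
&v_L=b_3, &&\text{(S3)}\\
&F(N,X)+\delta E(X)+2P(\theta,X)-2X\psi+\ell(X)=b_4(X), &&\text{(S4)}\\
&F(N,T)-\rho+2P(\theta,T)-2T\psi+\ell=b_5, &&\text{(S5)}\\
&P^{ab}\big(D_a\theta_b-\tfrac12\nabla_Nh_{ab}\big)+\ell=b_6, &&\text{(S6)}\\
&\Box_\gamma\psi+\mu\gamma^{ab}\big(D_av^\top_b-\tfrac12\nabla_Nh_{ab}\big)+\ell=b_7. &&\text{(S7)}
\end{aligned}
$$
The right sides corresponding to (3.3) are
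$$f=0,\quad b_2=s,\quad b_3=0,\quad b_4=-(\operatorname{div}\tilde s)^S,\quad b_5=-(\operatorname{div}\tilde s)(T),\quad b_6=-\tfrac12\vartheta,\quad b_7=\tfrac12\big(R'_\gamma(s)-\vartheta\big).$$

We solve (S1)–(S7) for arbitrary flat right sides and all $\delta\in[0,1]$. The parameter $\delta$ is used only to prove existence.

### 3.3 The energy estimate

Split $b_4=b_4'+b_4''$, where $b_4'$ is the restriction of a flat one-form on $M$, also called $b_4'$. If $\delta=0$, take $b_4''=0$ and omit its term below. Define
$$\mathcal E(t)=\int_{\Sigma_t}|h|_1^2+\int_{S_t}\big(|\xi|_1^2+|\psi|_1^2\big),$$
$$\mathcal B(t)=\|f\|^2_{L^2(M_t)}+\|(b_2,b_3)\|^2_{H^1(\mathcal T_t)}+\|b_4'\|^2_{H^1(M_t)}+\delta^{-1}\|b_4''\|^2_{L^2(\mathcal T_t)}+\|(b_5,b_6,b_7)\|^2_{L^2(\mathcal T_t)} .$$

**Proposition 7.** Every flat solution of (S1)–(S7) satisfies
$$\mathcal E(t)+\delta\int_{\mathcal T_t}|E^S|^2\le C\,\mathcal B(t).$$
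The constant is independent of $\delta$, and is uniform for $g$ in a $C^r$ neighbourhood, for some fixed $r$.

*Proof.* Put
$$I(t)=\mathcal B(t)+\int_0^t\mathcal E,\qquad \mathcal M(t)=\int_{\Sigma_t}\big(|F|^2+\rho^2\big)+\int_{S_t}|\theta|^2+\int_{\mathcal T_t}\rho^2 .$$
Integration from $t=0$ and the trace inequality give
$$\int_{\Sigma_t}|h|^2+\int_{S_t}\xi^2+\int_{\mathcal T_t}\big(|h|^2+|\xi|_1^2+|\psi|_1^2\big)\lesssim I,\qquad\int_{S_t}|h|^2\lesssim I^{1/2}\mathcal E^{1/2}. \tag{3.5}$$
If $w$ is the image of $h$ under a smooth bundle map, then (S1) gives $\|\Box w\|^2_{L^2(M_t)}\lesssim I$.

**Step 1: components with good traces.** Let $\pi=\mathrm{Id}-\zeta N\otimes N^\flat$ and $u=h(\pi\cdot,\pi\cdot)$. On $\mathcal T$ we have $u=h^\top$. Conditions (S2) and (S3) are Dirichlet conditions for $u$ and $v_L$, so Lemma 3 gives
$$[u]_t+[v_L]_t\lesssim I. \tag{3.6}$$
In particular, the tangential components $\nabla_Nh_{ab}$ have squared $L^2(\mathcal T_t)$ norm $\lesssim I$.

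Since $F(L,N)=F(T,N)$, we have
$$L(v_N)=F(T,N)+N(v_L)+O(|h|).$$
By (S5), (3.5) and (3.6), the right side has squared $L^2(\mathcal T_t)$ norm $\lesssim I+\mathcal M$. Apply Lemma 3 to $v_N$. Using $v_T=v_L-v_N$ and $D^av_a^\top=\rho-N(v_N)+O(|h|)$, we obtain
$$[v_N]_t+[v_T]_t+\int_{\mathcal T_t}|D^av_a^\top|^2\lesssim I+\mathcal M. \tag{3.7}$$

**Step 2: $\mathcal M$ controls the energy.** For $Y\in\{T,N\}$ and $X$ tangent to the leaves,
$$(\nabla_Yv)(X)=F(Y,X)+X(v_Y)+O(|v|).$$
On each leaf, the exterior derivative of $v^S$ is the restriction of $F$, and
$$\operatorname{div}^Sv^S=\rho+T(v_T)-N(v_N)+O(|v|). \tag{3.8}$$
The leaves are closed Riemannian manifolds. The Bochner identity therefore bounds the leafwise gradient of $v^S$ in $L^2$ by its exterior derivative, its divergence and $v^S$ itself. Integrating in $x$ and using (3.7), we get $\int_{\Sigma_t}|v|_1^2\lesssim I+\mathcal M$.

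The bundle map $h\mapsto(u,v)$ is injective. Where $\zeta<1$ this holds because $\pi$ is invertible. Where $\zeta=1$, the form $v$ supplies the components missing from $u$. Hence $\int_{\Sigma_t}|h|_1^2\lesssim I+\mathcal M$.

The trace inequality now bounds $d\xi=\theta-v^\top$ on $S_t$. By (3.6) and (3.7), the usual energy estimate for (S7) bounds $\psi$. Altogether,
$$\mathcal E\lesssim I+\mathcal M. \tag{3.9}$$

**Step 3: the cancellation.** The one-form
$$m_\beta:=\nabla^\alpha F_{\alpha\beta}+\nabla_\beta\rho=\Box v_\beta-\Lambda v_\beta$$
has squared $L^2(M_t)$ norm $\lesssim I$. Define the bulk current
$$J_\alpha=F_{\alpha\beta}E^\beta+\rho E_\alpha-\big(\tfrac14F^{\beta\sigma}F_{\beta\sigma}+\tfrac12\rho^2\big)T_\alpha .$$
Using $dF=0$, one finds
$$\operatorname{div}J=m(E)-\rho\,m(T)+O(|F|^2+\rho^2).$$
In an orthonormal frame $(e_i)$ of $T^\perp$,
$$J(T)=\tfrac12\sum_iE_i^2+\tfrac14\sum_{i,j}F_{ij}^2+\tfrac12\rho^2,\qquad J(N)=F(N,E^S)+\rho\,F(T,N).$$
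Thus $|J(N)|\le J(T)$. In the collar, $\nu$ is a boost of $T$ in the direction $N$. It follows that $J(\nu)\gtrsim|F|^2+\rho^2$.

On $\mathcal T$ define
$$j^a=\theta(T)P^{ab}\theta_b-\tfrac12P(\theta,\theta)T^a .$$
By admissibility,
$$\gamma(j,T)=-\tfrac12P(T,T)\,\theta(T)^2+\tfrac12P(\theta^S,\theta^S)\gtrsim|\theta|^2 .$$
Since $d\theta=F^\top$,
$$D_aj^a=\theta(T)P^{ab}D_a\theta_b-P(\theta,E^S)+O(|\theta|^2).$$
By (S6), (3.5) and (3.6), the first term on the right has integral $O(I)$. The divergence theorem on $M_t$ and on $\mathcal T_t$ therefore gives
$$\int_{\Sigma_t}J(\nu)+2\int_{S_t}\gamma(j,T)=\int_{\mathcal T_t}\Big(F(N,E^S)+2P(\theta,E^S)+\rho F(T,N)\Big)+O(I).$$

Insert (S4) with $X=E^S$. The term $2P(\theta,E^S)$ cancels exactly. By (S5), the integral of $\rho F(T,N)$ equals $-\int_{\mathcal T_t}\rho^2+O(I^{1/2}\mathcal M^{1/2})$. Hence, for some $c>0$,
$$c\,\mathcal M+\delta\int_{\mathcal T_t}|E^S|^2\le 2\int_{\mathcal T_t}F(T,D\psi)+\int_{\mathcal T_t}(b_4-\ell)(E^S)+C\big(I+I^{1/2}\mathcal M^{1/2}\big). \tag{3.10}$$

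**Step 4: the two remaining integrals.** On $\mathcal T$ we have the identity
$$F(T,D\psi)=D_a\big(v(D\psi)\,T^a-(T\psi)\,v^{\top a}\big)+(T\psi)\,D^av^\top_a-D^a\psi\,D_a(v_T)+O(|v||d\psi|).$$
The second derivatives of $\psi$ cancel in the divergence term. By (3.5), that term integrates to a corner term bounded by
$$C\int_{S_t}|v||d\psi|\lesssim I^{1/4}\mathcal E^{3/4}.$$
By (3.5) and (3.7), the other terms contribute $O\big(I^{1/2}(I+\mathcal M)^{1/2}\big)$.

Next, extend $\xi$, $\psi$ and the coefficients of $\ell$ to the collar independently of $x$. This gives a flat vector field $z$, supported in the collar and tangent to the leaves, which is dual to $b_4'-\ell$ on $\mathcal T$. It satisfies
$$\|z\|^2_{L^2(\Sigma_t)}\lesssim\|z\|^2_{H^1(M_t)}\lesssim I.$$
Consider the vector field
$$F(T,z)\,N+F(z,N)\,T+F(N,T)\,z .$$
Its normal component on $\mathcal T$ is $(b_4'-\ell)(E^S)$. Because $dF=0$, its divergence is $O(|z|_1|F|)$. Consequently
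$$\Big|\int_{\mathcal T_t}(b_4'-\ell)(E^S)\Big|\lesssim\int_{M_t}|z|_1|F|+\int_{\Sigma_t}|z||F|\lesssim I+I^{1/2}\mathcal M^{1/2}.$$
Finally, $\int_{\mathcal T_t} b_4''(E^S)\le\frac\delta2\int_{\mathcal T_t}|E^S|^2+CI$.

Substituting these bounds in (3.10) and using (3.9) gives
$$\mathcal M+\delta\int_{\mathcal T_t}|E^S|^2\lesssim I^{1/4}(I+\mathcal M)^{3/4}.$$
By Young's inequality the left side is $\lesssim I$. Then (3.9) gives $\mathcal E\lesssim\mathcal B+\int_0^t\mathcal E$, and Gronwall's lemma finishes the proof. ∎

### 3.4 Higher derivatives

Let $\mathcal E_k$ and $\mathcal B_k$ be $\mathcal E$ and $\mathcal B$ with up to $k$ more derivatives. Put $\langle g\rangle_j=1+\|g\|_{C^{j+r}}$, with $r$ fixed and large. We claim that
$$\sup_{[0,t]}\mathcal E_k+\delta\|E^S\|^2_{H^k(\mathcal T_t)}\le C_k\sum_{j\le k}\langle g\rangle_{k-j}^2\,\mathcal B_j(t), \tag{3.11}$$
with $C_k$ uniform in $\delta$ and in $g$ as before.

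Choose finitely many vector fields $Y$, independent of $g$ and tangent to $\mathcal T$, which span $TM$ away from $\mathcal T$. Include fields that span the tangent spaces of the level sets of $x$ near $\mathcal T$. Let them act through fixed connections.

For $|\alpha|\le k$, the field $Y^\alpha U$ solves (S1)–(S7), with differentiated data plus commutators on the right. Commuting $Y^\alpha$ with an operator of order $p$ gives an operator of order at most $p+k-1$. The commutators are therefore as follows.

| Equation | Order in $h$ | Order in $\xi,\psi$ | Norm required |
|---|---|---|---|
| (S1) | $k+1$ | absent | $L^2(M_t)$ |
| (S2), (S3) | $k-1$ | $k-1$ | $H^1(\mathcal T_t)$ |
| (S4) | $k$ | $k$ | $H^1(M_t)$ |
| (S5), (S6), (S7) | $k$ | $k+1$ | $L^2(\mathcal T_t)$ |

The commutator in (S4) is extended to the collar as in Step 4 and is included in $b_4'$. By the trace inequality, every squared norm in the table is bounded by a multiple of $\int_0^t\mathcal E_k$. The same is true of the $L^2(\mathcal T_t)$ norm of the commutator of $Y^\alpha$ with $h\mapsto E^S$.

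In these bounds, the terms that require $\mathcal E_k$ itself carry a number of derivatives of $g$ that does not depend on $k$. Those that require only $\mathcal E_j$ have coefficients bounded by $C_k\langle g\rangle_{k-j}$.

Proposition 7 applied to $Y^\alpha U$ controls all derivatives of order $k+1$, except those near $\mathcal T$ that contain $\partial_x^2h$. Since $g^{xx}>0$, these are recovered from (S1) by induction on the number of $x$-derivatives. Here we use that the derivatives of $f$ of order $j-1$ are bounded in $L^2(\Sigma_t)$ by $\|f\|_{H^j(M_t)}$. Thus
$$\mathcal E_k(t)+\delta\|E^S\|^2_{H^k(\mathcal T_t)}\le C_k\Big(\int_0^t\mathcal E_k+\sum_{j\le k}\langle g\rangle^2_{k-j}\mathcal B_j(t)+\sum_{j<k}\langle g\rangle_{k-j}^2\sup_{[0,t]}\mathcal E_j\Big).$$

Gronwall's lemma, induction on $k$, and the interpolation inequality $\langle g\rangle_i\langle g\rangle_j\lesssim\langle g\rangle_{i+j}$ give (3.11). Taking $b_4''=0$, extending $b_4$ to the collar, and interpolating once more gives the tame estimate.

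### 3.5 Existence

**The case $\delta=1$.** By (3.8), up to terms of order zero,
$$F(N,X)+E(X)=(\nabla_Lv)(X)-X(v_L),\qquad F(N,T)-\rho=L(v_T-v_N)-\operatorname{div}^Sv^S .$$
For given flat $(\xi,\psi)$, the problem (S1)–(S5) is therefore triangular, with
$$w_0=(h^\top,v_L),\qquad w_1=v^S,\qquad w_2=v_T-v_N .$$
Solve it for $h$ by Lemma 3.

Then solve (S6) and (S7) for a new pair $(\xi,\psi)$, using this $h$ and keeping the old pair in $\ell$. These are scalar wave equations on $\mathcal T$. Indeed, (1.1) makes $P^{ab}$ Lorentzian with $P(dt,dt)<0$, and the slices $S_t$ are closed.

Iterate this procedure. Let $e_i(t)$ be the squared $L^2(S_t)$ norm of all derivatives of order at most $k+1$ of the $i$th difference of iterates. The trace bound in Lemma 3 gives $e_{i+1}(t)\le C_k\int_0^te_i$. The iteration therefore converges in $C^\infty$ to a flat solution.

**The case $0<\delta<1$.** Let $U_\beta$ solve the system with $\delta=1$, $b_4=\beta$, and all other data zero. Let $\mathcal K\beta$ be the corresponding $E^S|_{\mathcal T}$. By (3.11), $\mathcal K$ extends boundedly to the $H^k$ completion of the flat sections.

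The same $U_\beta$ solves the system with parameter $\delta$ and
$$b_4=A_\delta\beta:=\beta-(1-\delta)\mathcal K\beta .$$
Estimate (3.11) with $b_4''=b_4$ gives $\|\mathcal K\beta\|_{H^k}\lesssim\delta^{-1}\|A_\delta\beta\|_{H^k}$. Hence
$$\|\beta\|_{H^k}\lesssim\delta^{-1}\|A_\delta\beta\|_{H^k}.$$
Since $A_1$ is the identity, the method of continuity shows that $A_\delta$ is invertible on each completion. It is therefore invertible on their intersection, which is the space of flat sections.

For general data, first solve with $\delta=1$. Then add the $U_\beta$ that corrects the error in (S4).

**The case $\delta=0$.** For fixed data, (3.11) with $b_4''=0$ bounds the solutions in every $H^k$, uniformly in $\delta$. As $\delta\to0$, a subsequence converges in $C^\infty$ to a flat solution.

Uniqueness and causality follow from Proposition 7. This proves Proposition 6. ∎

## 4. Inverting the boundary data map

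### 4.1 A chart on the space of vacuum metrics

Proposition 6 applies only at vacuum metrics. We therefore first parametrize these by auxiliary, gauge-dependent data.

Fix a metric $g_0$, with connection $\mathring\nabla$ and null vector $L_0=T_0+N_0$. For $g$ near $g_0$, with $g-g_0$ flat, put
$$\mathfrak g=\frac{dv_g}{dv_{g_0}}\,g^{-1},\qquad V^\beta=g^{\alpha\sigma}(\Gamma-\mathring\Gamma)^\beta_{\alpha\sigma}=-\frac{dv_{g_0}}{dv_g}\mathring\nabla_\alpha\mathfrak g^{\alpha\beta}.$$
Since $\dim M\ge3$, we may use $w=\mathfrak g-g_0^{-1}$ as a coordinate in place of $g$. Along $\mathcal T$, write uniquely
$$w=w_0+L_0\otimes w_1+w_1\otimes L_0+w_2\,L_0\otimes L_0,$$
with $w_0$ and $w_1$ tangent to $\mathcal T$. Set $q(g)=w_0$ and
$$\Phi(w)=\Big(\mathcal G(g)-\tfrac12\mathcal L_Vg-\mathcal G(g_0),\ \ \mathring\nabla_\alpha w^{\alpha\beta}\big|_{\mathcal T},\ \ w_0\Big).$$

The linearization of the first component is a wave operator composed with a bundle isomorphism. Up to terms of order zero, the second component is
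$$\big(\nabla_{L_0}w_1+\operatorname{div}w_0\big)+\big(L_0w_2+\operatorname{div}w_1\big)L_0 .$$
For $g$ near $g_0$, the vector $L_0$ is a positive multiple of a vector $N+T'$ as in Section 2.1. So $D\Phi(w)$ is a triangular problem. By Lemmas 3 and 4, $\Phi$ has a smooth tame causal local inverse.

Suppose that $\mathcal G(g)=\frac12\mathcal L_Vg$ on $M_t$ and $V=0$ on $\mathcal T_t$. The Bianchi identity gives $\Box V+\operatorname{Ric}(V)=0$. As $V$ is flat, it vanishes, and $g$ is vacuum on $M_t$. This has three consequences.

**(V1)** If $\mathcal G(g_0)$ is flat, there is a vacuum metric on some $M_\epsilon$ that differs from $g_0$ by a flat tensor. It is given by $\Phi^{-1}(-\eta_\epsilon\mathcal G(g_0),0,0)$, which exists by (2.1).

**(V2)** If $g_0$ is vacuum, then $\Phi^{-1}(0,0,q)$ defines a smooth tame causal family $g[q]$ of vacuum metrics on $M$, with $V=0$. Since $D\Phi$ is invertible, the derivative of this family at $g=g[q]$ is an isomorphism onto
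$$\mathcal S_g=\{\dot g\text{ flat}:\ \mathcal G'(\dot g)=0,\ V'(\dot g)=0\}.$$
Its inverse, $\dot g\mapsto\dot q$, is pointwise algebraic on $\mathcal T$.

**(V3)** Let $g_0$ be vacuum. Let $g'$ be vacuum near $\Sigma_0$, with $V(g')=0$ and $g'-g_0$ flat. Then $g'=g[\eta_\epsilon q(g')]$ on $M_\epsilon$ for small $\epsilon$. Indeed, if $w'$ is the coordinate of $g'$, then $\Phi(\eta_\epsilon w')=(0,0,\eta_\epsilon q(g'))$ for $t\le\epsilon$, and $\Phi^{-1}$ is causal.

### 4.2 The covariant data are coordinates

Now let $g_0$ be vacuum and admissible on $\mathcal T$. Represent conformal classes near $[\gamma_0]$ by the $\gamma_0$-trace-free tensors
$$c(\gamma)=\frac{n\,\gamma}{\operatorname{tr}_{\gamma_0}\gamma}-\gamma_0 .$$
Define the smooth tame map
$$\Psi(q)=\Big(c\big(\gamma(g[q])\big),\ \Theta(g[q])-\Theta(g_0)\Big).$$

**Proposition 8.** The map $\Psi$ has a smooth tame causal local inverse near $0$.

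*Proof.* For small $q$, the metric $g=g[q]$ is vacuum and admissible. The equation $Dc(\dot\gamma)=\dot c$ says that $\dot\gamma-s$ is a multiple of $\gamma$, where $s=\frac1n(\operatorname{tr}_{\gamma_0}\gamma)\,\dot c$. By (V2) and Lemma 4, it suffices to solve
$$\dot g\in\mathcal S_g,\qquad\dot\gamma\equiv s\pmod\gamma,\qquad\dot\Theta=\vartheta \tag{4.1}$$
uniquely, tamely and causally. We use that $Z\mapsto V'(\mathcal L_Zg)$ equals $\Box_gZ$ plus terms of order at most one.

*Existence.* Take $(h,\xi,\phi)$ from Proposition 6. By Lemma 5, $\mathcal G'(h)=0$. Use Lemma 3 to find the flat solution of
$$V'(\mathcal L_Zg)=-V'(h),\qquad Z|_{\mathcal T}=\xi N .$$
Then $\dot g=h+\mathcal L_Zg$ solves (4.1). Both steps are tame and causal.

*Uniqueness.* Let $\dot g$ solve (4.1) with $s=0$ and $\vartheta=0$, and write $\dot\gamma=2\phi\gamma$. We seek a flat $Z$ such that $h=\dot g-\mathcal L_Zg$ satisfies
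$$\operatorname{div}\bar h=0\ \text{ in }M,\qquad Z^\top=0\ \text{ and }\ \bar h(N,L)=0\ \text{ on }\mathcal T .$$
We have $\operatorname{div}\overline{\mathcal L_Zg}=\Box Z^\flat+\Lambda Z^\flat$ and
$$\overline{\mathcal L_Zg}\,(N,L)=L(Z_N)+N(Z_T)-D^aZ_a^\top+O(Z).$$
This is a triangular problem with $w_0=Z^\top$ and $w_1=Z_N$, so $Z$ exists.

Put $\xi=Z_N|_{\mathcal T}$. By (3.2), $\mathcal Ah=0$. By (3.1), $\dot Q=\dot\Theta=0$. Thus $(h,\xi,\phi)$ solves the homogeneous problem (3.3), and it vanishes by Proposition 6.

It follows that $\dot g=\mathcal L_Zg$, with $Z|_{\mathcal T}=0$ and $V'(\mathcal L_Zg)=0$. Lemma 3 gives $Z=0$, so $\dot g=0$. ∎

## 5. Taylor series at the initial slice

**Lemma 9.** Let $g$ be vacuum and admissible on $S_0$.

(i) Let $g'$ be a formal solution for $\mathcal D_\mu(g)$. There is a diffeomorphism $\varphi$ between neighbourhoods of $\Sigma_0$, equal to the identity on $\Sigma_0\cup\mathcal T$, such that $\varphi^*g'-g$ is flat.

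(ii) If compatible data $d_i$ converge to $\mathcal D_\mu(g)$, then for large $i$ they have formal solutions $\hat g_i$ on $M$ with $\hat g_i\to g$.

*Proof.* Extend a formal solution smoothly past the boundary of $M$. Let $\kappa$ be the map to Gaussian normal coordinates based on $\Sigma_0$. It takes values in $\mathbb R\times\tilde\Sigma$, where $\tilde\Sigma\supset\Sigma$ is a fixed open manifold.

In these coordinates the metric is $G=-dy^2+G_y$, and the Einstein equations hold to infinite order along $\{0\}\times\Sigma$. They express $\partial_y^2G_y$ in terms with fewer $y$-derivatives. So the full jet of $G$ along $\{0\}\times\Sigma$ is determined by $(g_\Sigma,K)$, and depends continuously on it.

We claim that the data also determine, continuously, the Taylor series at $t=0$ of the embedding $\iota=\kappa|_{\mathcal T}$.

At points of $S_0$, the metric $\gamma$ is the unique member of its conformal class that agrees with $g_\Sigma$ on $TS$. This determines $T$. The angle $\omega$ determines $d\iota(T)$ and $N$. Hence $d\iota$ and $\chi|_{TS}$ are determined on $S_0$. So is
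$$P(dt,dt)=-(Tt)^2\,(\mu+\operatorname{tr}_S\chi).$$
This is nonzero for admissible data, and for all data near them.

Now let $j\ge2$, and suppose the Taylor coefficients of $\iota$ of order less than $j$ are known. Work in local coordinates, and change the coefficient of $t^j$ by $d\iota(X)+\xi N$. The effects are:

- the coefficient of $t^{j-1}$ in $\gamma$ changes by $j\,(dt\otimes X^\flat+X^\flat\otimes dt)$;
- the coefficient of $t^{j-2}$ in $\chi$ changes by $-j(j-1)\,\xi\,dt\otimes dt$;
- the coefficient of $t^{j-2}$ in $Q$ changes by $-2j(j-1)\,\xi\,P(dt,dt)$.

The last formula is exact also for $j=2$, because $(\operatorname{tr}B)^2=B^{ab}B_{ab}$ when $B$ has rank one. Higher coefficients of $\iota$ do not enter these three quantities.

The data prescribe the first quantity modulo $\gamma$. They also prescribe the third, since $\Theta-Q$ is flat by (3.1). The linear map from $(X,\xi)$ to these two prescribed quantities is injective. Indeed, $dt\otimes X^\flat+X^\flat\otimes dt$ vanishes on $TS\times TS$, so it is a multiple of $\gamma$ only if $X=0$, and $P(dt,dt)\ne0$.

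The $j$th coefficient is thus the unique solution of an injective linear system. The entries of this system depend continuously on the data and on the lower coefficients. This proves the claim. It also shows that $\chi$ on $S_0$, and hence admissibility, is determined by the data.

(i) The map $\kappa'^{-1}\circ\kappa$ fixes $\Sigma_0$ and pulls $g'$ back to $g$ up to a flat error. On $\mathcal T$ it differs from the identity by a flat map. Write it as $\exp Z$ for an auxiliary Riemannian metric, and subtract from $Z$ a flat extension of $Z|_{\mathcal T}$. The resulting map is $\varphi$.

(ii) Choose any formal solutions for the $d_i$. By the claim, the jets of their $G_i$ and $\iota_i$ converge to those of the $G$ and $\iota$ belonging to $g$.

By the Borel and Seeley extension theorems, taking these jets is a continuous linear surjection of Fréchet spaces. (For maps, we work in an exponential chart at $\kappa$.) By the open mapping theorem, null sequences of jets lift to null sequences.

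There are therefore metrics $\tilde G_i\to G$ with the jets of $G_i$. There are also maps $\tilde\kappa_i\to\kappa$, equal to $\kappa$ on $\Sigma_0$, whose restrictions to $\mathcal T$ have the jets of $\iota_i$. For a fixed small $\epsilon$, take
$$\hat g_i=g+\eta_\epsilon\big(\tilde\kappa_i^*\tilde G_i-g\big).\qquad ∎$$

## 6. Proofs of the main results

**Theorem 1(a).** By (V1), after shortening the time interval we may assume that the formal solution $g_0$ is vacuum and admissible on $\mathcal T$. Let $([\sigma],\Theta)$ be the prescribed boundary data. The pair
$$b=\big(c(\sigma),\ \Theta-\Theta(g_0)\big)$$
is defined near $t=0$ and is flat. By (2.1) and Proposition 8, $q=\Psi^{-1}(\eta_\epsilon b)$ exists for small $\epsilon$. The metric $g[q]$ is vacuum and has the prescribed boundary data for $t\le\epsilon$. It has the prescribed initial data and angle because $g[q]-g_0$ is flat.

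**Theorem 1(b).** Let $g$ and $g'$ have the same admissible data. Shorten the time interval so that $g$ is admissible on $\mathcal T$, and take $g_0=g$ in Section 4. By Lemma 9(i), we may assume that $g'-g$ is flat.

Extend $g$ smoothly past $\partial M$. We seek a wave map $\varphi=\exp Z$ from $g'$ to this extension, with $Z$ flat and $Z|_{\mathcal T}=0$. This is a semilinear Dirichlet problem whose source is the flat field $V(g')$. It is solvable for a short time, by Lemmas 3 and 4 and (2.1).

The map $\varphi$ is a diffeomorphism between neighbourhoods of $\Sigma_0$ in $M$, and it is the identity on $\Sigma_0\cup\mathcal T$. Replacing $g'$ by $\varphi_*g'$, we may also assume that $V(g')=0$.

Put $q_\epsilon=\eta_\epsilon q(g')$. By (V3), $g'=g[q_\epsilon]$ on $M_\epsilon$. Since the data of $g$ and $g'$ agree, $\Psi(q_\epsilon)=0$ for $t\le\epsilon$. For small $\epsilon$, causality of $\Psi^{-1}$ gives $q_\epsilon=0$ for $t\le\epsilon$. Causality of $q\mapsto g[q]$ then gives $g'=g$ on $M_\epsilon$.

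**Theorem 1(c).** Take $\hat g_i\to g$ from Lemma 9(ii), and use these metrics as backgrounds in Section 4.1, keeping $L_0$ fixed. The resulting maps $\Phi_i$ satisfy uniform bounds. The tensors $\mathcal G(\hat g_i)$ are flat and tend to $0$. By Lemma 4,
$$\Phi_i^{-1}\big(-\mathcal G(\hat g_i),0,0\big)$$
defines vacuum metrics $g_i^0\to g$ on all of $M$. They are still formal solutions for $d_i$.

Now use the $g_i^0$ as backgrounds, identifying their trace-free bundles by projection. They are uniformly admissible and bounded in every $C^k$. So the maps $q\mapsto g_i[q]$ and $\Psi_i$, and the inverses of $D\Psi_i$, satisfy uniform bounds.

The discrepancy $b_i$ between $d_i$ and the boundary data of $g_i^0$ is flat and tends to $0$. By Lemma 4, $g_i=g_i[\Psi_i^{-1}(b_i)]$ is defined for large $i$. It has data $d_i$ and converges to $g$.

**Theorem 1(d).** We have $P(T,T)=-\mu-\operatorname{tr}_{S_t}\chi$, and $P=\mu\gamma+(H\gamma-\chi)$ on $TS_t$. Since $\mathcal T$ is compact, (1.1) holds everywhere for all large $\mu$. ∎

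**Corollary 2.** The first statement implies the second because the data are covariant.

Conversely, suppose the two diffeomorphisms are given. Push $\partial_t$ forward by the boundary diffeomorphism, and extend the result to a vector field on $M'$ pointing to the future of $\Sigma'_0$. Its flow extends the two maps to one diffeomorphism between neighbourhoods of the initial slices. The pullback of $g'$ by this diffeomorphism has the same admissible data as $g$, and Theorem 1(b) applies. ∎

## References

1. Z. An, M. T. Anderson, *On the initial boundary value problem for the vacuum Einstein equations and geometric uniqueness*, arXiv:2005.01623.
2. Z. An, M. T. Anderson, *The initial boundary value problem and quasi-local Hamiltonians in general relativity*, Class. Quantum Grav. 38 (2021), arXiv:2103.15673.
3. Z. An, M. T. Anderson, *Well-posed geometric boundary data in General Relativity, I: Dirichlet boundary data*, arXiv:2505.07128.
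4. Z. An, M. T. Anderson, *Well-posed geometric boundary data in General Relativity, II: twisted Dirichlet boundary data*, arXiv:2507.15567.
5. Z. An, M. T. Anderson, *Well-posed geometric boundary data in General Relativity, III: conformal-mean curvature boundary data*, arXiv:2503.12599.
6. M. T. Anderson, *On boundary value problems for Einstein metrics*, Geom. Topol. 12 (2008), 2009–2045.
7. D. Anninos, R. Arias, D. A. Galante, *Umbilic observatories*, arXiv:2610.40783.
8. G. Dvali, G. Gabadadze, M. Porrati, *4D gravity on a brane in 5D Minkowski space*, Phys. Lett. B 485 (2000), 208–214.
9. G. Fournodavlos, J. Smulevici, *The initial boundary value problem for the Einstein equations with totally geodesic timelike boundary*, arXiv:2006.01498.
10. G. Fournodavlos, J. Smulevici, *The initial boundary value problem in General Relativity: the umbilic case*, arXiv:2104.08851.
11. H. Friedrich, *Initial boundary value problems for Einstein's field equations and geometric uniqueness*, Gen. Relativ. Gravit. 41 (2009), 1947–1966.
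12. H. Friedrich, G. Nagy, *The initial boundary value problem for Einstein's vacuum field equation*, Comm. Math. Phys. 201 (1999), 619–655.
13. R. S. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982), 65–222.
14. H.-O. Kreiss, O. Reula, O. Sarbach, J. Winicour, *Boundary conditions for coupled quasilinear wave equations with application to isolated systems*, Comm. Math. Phys. 289 (2009), 1099–1129.
15. H.-O. Kreiss, J. Winicour, *Problems which are well posed in a generalized sense with applications to the Einstein equations*, Class. Quantum Grav. 23 (2006), S405–S420.
16. X. Liu, H. S. Reall, J. E. Santos, T. Wiseman, *Ill-posedness of the Cauchy problem for linearized gravity in a cavity with conformal boundary conditions*, arXiv:2505.20410.
17. R. Sakamoto, *Hyperbolic Boundary Value Problems*, Cambridge University Press, 1982.
18. C. Stevens, J. A. Valiente Kroon, *Wellposedness of the initial boundary value problem for the conformal field equations*, arXiv:2604.24931.
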